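\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{claim*}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the Claim]}{\end{proof}}

\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\con}{cong}
\DeclareMathOperator{\pos}{pos}
\newcommand{\la}{\mathtt{a}}
\newcommand{\lb}{\mathtt{b}}
\newcommand{\PP}{\mathcal{P}}

\title{Twin-width is hard to approximate on graphs of bounded path-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Optimal or almost optimal contraction sequences can be computed in fixed-parameter time when the parameter is the feedback edge number, the vertex integrity or the tree-depth of the input graph. It has been asked whether this extends to tree-width or clique-width.

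We show that it does not, unless $\mathrm{P}=\mathrm{NP}$. For every $t\geq 10$ there is a constant~$w$ such that, among graphs of path-width at most~$w$, it is NP-hard to distinguish twin-width at most $8t+2$ from twin-width at least $\lfloor 2^t/t\rfloor-1$. This excludes constant-factor, polynomial and all subexponential approximation guarantees, even if the exponent of the running time may depend on the path-width. The hard instances have bounded bandwidth after the deletion of a constant number of vertices. These vertices are needed: given a layout of bounded bandwidth, twin-width can be approximated within a constant factor.
\end{abstract}

\section{Introduction}
Twin-width was introduced by Bonnet, Kim, Thomass\'e and Watrigant~\cite{tww1}. A \emph{contraction sequence} of a graph~$G$ starts from the partition of $V(G)$ into singletons and merges two parts at a time until one part is left. Two parts are joined by a \emph{red edge} if there is both an edge and a non-edge between them. The \emph{width} of the sequence is the largest number of red edges that ever meet in one part, and the \emph{twin-width} $\tww(G)$ is the least width of a contraction sequence.

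The main algorithms for graphs of small twin-width, such as the one for first-order model checking~\cite{tww1}, expect a contraction sequence as part of their input. Finding an optimal one is hard: Berg\'e, Bonnet and D\'epr\'es~\cite{BBD} proved that deciding $\tww(G)\leq 4$ is NP-complete.

\subparagraph*{Motivation.}
Balab\'an, Ganian and Rocton~\cite{BGR1} asked which structural parameters make it possible to compute optimal or near-optimal contraction sequences. They listed tree-depth, tree-width and clique-width as open cases~\cite[Figure~1]{BGR1}. The published answers so far are positive. Fixed-parameter algorithms achieve width $\tww(G)+1$ for the feedback edge number~\cite{BGR1} and width $2\tww(G)$ for the vertex integrity~\cite{BGR2}. Ganian and Rocton~\cite{GR} made the second algorithm exact and gave an approximation for tree-depth. Recently, Depian, Ganian, Greilhuber, Gr\"undel and Wietheger~\cite{DGGGW} obtained an exact algorithm for tree-depth.

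Path-width and tree-width are the next parameters in line, and there are reasons to expect an algorithm. Graphs of bounded tree-width have bounded twin-width~\cite{tww1,JP}, and the closely related clique-width can be computed exactly on them in linear time~\cite{EGW}.

\subparagraph*{Our results.}
We answer the question for path-width, tree-width and clique-width in the negative, with an exponential gap. A \emph{strong path decomposition} of width~$w$ splits the vertex set into a sequence of bags of size at most~$w$ such that edges only run inside a bag or between consecutive bags.

\begin{restatable}{theorem}{Main}\label{thm:main}
Let $t\geq 10$ be an integer and $w=6^{t+2^t}$. Given a graph~$G$, a set~$X$ of at most~$w$ vertices and a strong path decomposition of $G-X$ of width at most~$w$, it is NP-hard to distinguish between
\[\tww(G)\leq 8t+2\qquad\text{and}\qquad \tww(G)\geq \lfloor 2^t/t\rfloor-1.\]
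\end{restatable}

These graphs have path-width less than $3w$, which gives the following.

\begin{restatable}{corollary}{Approx}\label{cor:approx}
For every function~$g$ with $g(d)=O(2^{d/9})$ there is a constant~$k$ such that, unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm computes a contraction sequence of width at most $g(\tww(G))$ for every graph~$G$ of path-width at most~$k$.
\end{restatable}

Bounded path-width implies bounded tree-width, clique-width and rank-width. So none of these four parameters admits an algorithm with running time $n^{f(k)}$ and an additive, constant-factor, polynomial or subexponential guarantee, unless $\mathrm{P}=\mathrm{NP}$. We know of no published hardness result for twin-width on a class of bounded tree-width, even for the exact problem. For arbitrary graphs, the best published inapproximability factor we know is the factor $5/4$ from~\cite{BBD}. The question in~\cite{BGR1} also allows guarantees given by arbitrary functions of the twin-width. We make no claim about functions that grow like $2^{d/8}$ or faster.

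The combinatorial core of the proof is a scheduling problem. The nodes of an acyclic digraph have to be executed in a topological order. Some arcs are colored, and such an arc occupies its color from the execution of its tail to the execution of its head. The \emph{congestion} $\con(H)$ of such a \emph{lock digraph}~$H$ is the least possible number of arcs that occupy one color at the same time.

\begin{restatable}{theorem}{Sched}\label{thm:sched}
Let $r\geq 2$ be an integer. Given a lock digraph~$H$ with $6^r$ colors and a path decomposition of~$H$ with bags of size at most $3\cdot 6^r$, it is NP-hard to distinguish between $\con(H)\leq 1$ and $\con(H)\geq r$.
\end{restatable}

Finally, we show that the set~$X$ cannot be dropped from Theorem~\ref{thm:main}. For strong path decompositions, the following theorem yields width at most $3\tww(G)+6$.

\begin{restatable}{theorem}{Positive}\label{thm:positive}
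Given an $n$-vertex graph~$G$ and a strong tree decomposition of~$G$ of width~$k$ whose tree has maximum degree at most~$\delta$, a contraction sequence of width at most $(\delta+1)(\tww(G)+2)$ can be computed in time $f(k,\delta)\cdot n^{O(1)}$, for a computable function~$f$.
\end{restatable}

\subparagraph*{Separators as scarce resources.}
Our starting point is the method of Heinrich and Ra{\ss}mann~\cite{HR} for graphs with tree-structured decompositions. They contract each piece while \emph{respecting} its separator, that is, without creating red edges at it. They then merge the remains of the pieces one after the other, so that red edges do not pile up. The resulting bound is exponential in the size of the separators but only linear in the size of the bags. The reason is that respecting a separator of size~$t$ can leave $2^t$ vertices behind.

We turn this difference into a gap. Our pieces have $2^t$ vertices, and the separator towards the next piece divides them into only~$t$ classes. In this direction the method of~\cite{HR} applies and gives width $O(t)$. In the opposite direction all $2^t$ neighborhoods occur, and this forces every sequence of small width to treat the pieces in a prescribed order. Some pieces also have all $2^t$ neighborhoods in a second set of~$t$ vertices, which is shared by many pieces. A sequence of small width cannot afford to respect this set, so it puts red edges there. The set can carry only a few red edges at a time, and thus it behaves like a color of a lock digraph.

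\subparagraph*{Further related work.}
Bonnet and D\'epr\'es~\cite{BD} showed that twin-width can be exponential in tree-width, nearly matching the upper bound of Jacob and Pilipczuk~\cite{JP}. Two steps of our Lemma~\ref{lem:sound} adapt their argument: a vertex cannot be contracted before many of its neighbors are, and only a few parts can mix neighborhoods in a small vertex set. Gadgets that force the order of contractions appear in~\cite{BBD}. Long subdivisions are folded onto a red tree in~\cite{tww2,BBD}, and we fold them onto a red path. Congestion is a colored relative of Sethi's register sufficiency problem~\cite{Sethi}. The nested construction for Theorem~\ref{thm:sched} is in the spirit of lower bounds for load balancing~\cite{ANR,CN}.

\subparagraph*{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thm:sched} is proved in Section~\ref{sec:sched}. In Section~\ref{sec:tww} we translate lock digraphs into graphs and obtain Theorem~\ref{thm:main} and Corollary~\ref{cor:approx}. Section~\ref{sec:positive} contains the proof of Theorem~\ref{thm:positive}. The only external result that the proofs use is the NP-hardness of \textsc{3-Sat}.

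\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\dots,n\}$. Graphs and digraphs are finite and simple. We speak of \emph{vertices} and \emph{edges} in graphs, and of \emph{nodes} and \emph{arcs} in digraphs. A decomposition of a digraph is a decomposition of its underlying graph.

\subparagraph*{Twin-width.}
Let~$\PP$ be a partition of $V(G)$. Two distinct parts are \emph{red neighbors} if they are neither complete nor anticomplete to each other. The \emph{red degree} of a part is the number of its red neighbors. A \emph{partial contraction sequence} is a sequence of partitions that starts with the partition into singletons and in which each further partition arises by merging two parts of the previous one. Its \emph{width} is the maximum red degree of a part in any of these partitions. It is a \emph{contraction sequence} if it ends with a single part.

A vertex \emph{distinguishes} two other vertices if it is adjacent to exactly one of them. Such a vertex lies in their part or in a red neighbor of it whenever the two share a part. This gives the following.

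\begin{observation}\label{obs}
Let~$\PP$ be a partition of maximum red degree at most~$D$.
\begin{enumerate}
\item If two vertices share a part, then the vertices that distinguish them lie in at most $D+1$ parts.
\item For every vertex~$x$, at most $D+1$ parts contain two vertices that are distinguished by~$x$.
\end{enumerate}
\end{observation}

\subparagraph*{Decompositions.}
A \emph{path decomposition} of~$G$ is a sequence of vertex sets, called \emph{bags}, such that each vertex occurs in a non-empty set of consecutive bags and each edge lies in some bag. The \emph{path-width} of~$G$ is the minimum, over all path decompositions, of the largest bag size minus one.

A \emph{strong tree decomposition} of~$G$ consists of a tree~$T$ and pairwise disjoint bags $B_i$, $i\in V(T)$, that cover $V(G)$. Each edge of~$G$ has to lie inside a bag or join the bags of two adjacent nodes of~$T$. The \emph{width} is the largest bag size. If~$T$ is a path, we have a \emph{strong path decomposition}. The least width of a strong path decomposition and the bandwidth agree up to a factor of two, provided that~$G$ has an edge. If $B_1,B_2,\dots$ is a strong path decomposition of $G-X$, then the sets $X\cup B_i\cup B_{i+1}$ form a path decomposition of~$G$.

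\subparagraph*{Schedules and lock digraphs.}
A \emph{schedule} of an acyclic digraph is a topological order $v_1,\dots,v_n$ of its nodes. At \emph{time}~$i$, the nodes $v_1,\dots,v_i$ are \emph{executed}. An arc is \emph{open} if its tail is executed and its head is not. An executed node is \emph{active} if it is the tail of an open arc, and \emph{finished} otherwise.

A \emph{lock digraph} is an acyclic digraph~$H$ with in-degrees and out-degrees at most~$2$, together with a matching whose arcs are colored. These arcs are the \emph{lock arcs}, and all others are \emph{control arcs}. The \emph{congestion} of a schedule is the largest number of lock arcs of one color that are open at the same time. We write $\con(H)$ for the minimum congestion of a schedule of~$H$.

\section{Schedules of lock digraphs}\label{sec:sched}
\subsection{Supersequences with prescribed letters}
Let $\Sigma=\{\la,\lb,\#\}$. An instance of the \emph{supersequence problem} consists of non-empty words $x^1,\dots,x^p$ over~$\Sigma$ and positive integers $m_\sigma$, $\sigma\in\Sigma$, written in unary. A \emph{solution} is a word that has exactly $m_\sigma$ occurrences of each letter~$\sigma$ and contains every $x^i$ as a subsequence. The hardness of such problems is classical~\cite{Maier,RU}. Since we prescribe the number of occurrences of each letter, we include a proof.

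\begin{lemma}\label{lem:super}
It is NP-hard to decide whether an instance of the supersequence problem has a solution.
\end{lemma}
\begin{proof}
We reduce from \textsc{3-Sat} with variables $\xi_1,\dots,\xi_n$ and three distinct variables per clause. Set $\ell=2n$, $m_\la=m_\lb=\ell$ and $m_\#=\ell-1$. The first two words are $\la\#\la\#\cdots\#\la$ and $\lb\#\lb\#\cdots\#\lb$, each with $\ell-1$ letters~$\#$. A word with the prescribed letters contains both of them if and only if it has the form
\[y=y_1\#y_2\#\cdots\#y_\ell\qquad\text{with } y_h\in\{\la\lb,\lb\la\}\text{ for all } h\in[\ell].\]
We call $y_h$ the $h$-th \emph{slot}, and we read $\xi_i$ as true if $y_{2i}=\la\lb$.

Consider a clause whose literals use the variables with indices $i_1<i_2<i_3$. For $s\in[3]$ set $h_s=2i_s-s+1$, so that $h_1<h_2<h_3\leq\ell-2$. The clause contributes the word $z=z_1\#z_2\#\cdots\#z_{\ell-2}$. Here $z_{h_s}$ is $\la\lb$ if the $s$-th literal is positive and $\lb\la$ if it is negative, and all other $z_h$ are empty. It suffices to show that~$z$ is a subsequence of~$y$ if and only if the clause is satisfied.

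An embedding of~$z$ uses all but two letters~$\#$ of~$y$. Hence it exists if and only if the slots can be split into $\ell-2$ non-empty runs of consecutive slots such that each $z_h$ is a subsequence of the $h$-th run. A run of two or more slots contains both $\la\lb$ and $\lb\la$.

If the $s$-th literal is true, we give two slots to each of the two runs $h_{s'}$ with $s'\neq s$ and one slot to every other run. Then run $h_s$ consists of slot $h_s+s-1=2i_s$, which equals $z_{h_s}$.

Now suppose that all three literals are false and that a suitable splitting exists. Let $h+e_h$ be the number of slots in the first~$h$ runs, so $0=e_0\leq e_1\leq\dots\leq e_{\ell-2}=2$. We show $e_{h_s}\geq s$ by induction on~$s$. We know that $e_{h_s-1}\geq s-1$. If $e_{h_s}=s-1$, then run $h_s$ consists of the single slot $2i_s$, which differs from $z_{h_s}$. Thus $e_{h_3}\geq 3$, a contradiction.
\end{proof}

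\subsection{Clocks and readers}
Fix~$r$ and an instance of the supersequence problem. We use one \emph{clock} for each letter, and the order in which the clocks tick will spell out a word. One \emph{reader} for each $x^i$ checks that this word contains $x^i$. A reader observes a clock by running a nested copy of the whole construction on colors that the clock should currently not occupy.

Let $\Phi=\Sigma\times\{0,1\}$. The colors are the $6^r$ words in $\Phi^r$. For a word~$c$ over~$\Phi$ of length at most~$r$, let $L(c)$ be the set of colors with prefix~$c$. Set $N=2(m_\la+m_\lb+m_\#)+1$.

We compose digraphs that have a designated \emph{source} and \emph{sink}, and in which each node lies on a path of control arcs from the source to the sink. The \emph{series composition} $F_1;\dots;F_q$ joins the sink of each $F_i$ to the source of $F_{i+1}$. The \emph{parallel composition} $\mathrm{Par}(F_1,\dots,F_q)$ adds two directed paths $f_1\cdots f_q$ and $g_1\cdots g_q$, an arc from $f_i$ to the source of $F_i$, and an arc from the sink of $F_i$ to $g_i$, for all $i\in[q]$. Its source is $f_1$ and its sink is $g_q$. All arcs added by these operations are control arcs.

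We define a lock digraph $H(c)$ with colors in $L(c)$ by downward induction on $|c|$. If $|c|=r$, then $H(c)$ is a single node. Otherwise it is made of the following components.
\begin{enumerate}
\item For $\sigma\in\Sigma$ and $0\leq j\leq 2m_\sigma$, the \emph{batch} $(\sigma,j)$ consists of new disjoint lock arcs, one of each color in $L(c\,(\sigma,j\bmod 2))$. A directed path $A_{\sigma,j}$ of control arcs runs through their tails, and a directed path $R_{\sigma,j}$ of control arcs runs through their heads.
\item The \emph{clock} of~$\sigma$ is
\[A_{\sigma,1};\,R_{\sigma,0};\,A_{\sigma,2};\,R_{\sigma,1};\,\dots;\,A_{\sigma,2m_\sigma};\,R_{\sigma,2m_\sigma-1}.\]
\item For $(\sigma,i)\in\Phi$, a \emph{$(\sigma,i)$-test} is the series composition of~$N$ new copies of $H(c\,(\sigma,i))$.
\item The \emph{reader} of a word $\sigma_1\cdots\sigma_\ell$ is the series composition of a $(\sigma_1,1)$-test, a $(\sigma_1,0)$-test, a $(\sigma_2,1)$-test, a $(\sigma_2,0)$-test, and so on.
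\end{enumerate}
With~$P$ denoting the parallel composition of the three clocks and the readers of $x^1,\dots,x^p$, we set
\[H(c)=A_{\la,0};\,A_{\lb,0};\,A_{\#,0};\;P;\;R_{\la,2m_\la};\,R_{\lb,2m_\lb};\,R_{\#,2m_\#},\]
together with the lock arcs of all batches. We call the three paths before~$P$ the \emph{prologue} and the three paths after~$P$ the \emph{epilogue}. The head of each lock arc is reachable from its tail along control arcs, but not along a single one. Thus $H(c)$ is acyclic and simple. All in-degrees and out-degrees are at most~$2$, so $H(c)$ is a lock digraph.

\begin{lemma}\label{lem:size}
For fixed~$r$, the digraph $H(c)$ and a path decomposition of it with bags of size at most $3\cdot 6^{r-|c|}$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
Each of the~$r$ levels increases the size by a polynomial factor. We construct the decomposition by induction on $j=r-|c|$, the case $j=0$ being trivial.

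The $6^j$ nodes of the prologue and the epilogue are put into every bag. We then treat the clocks and readers one after the other. During the $i$-th of them we keep $f_i$ and $g_i$ in all bags, and we pass to the next one through a bag containing $f_i,g_i,f_{i+1},g_{i+1}$.

In a clock, every arc lies within four consecutive paths of its series composition. So bags with $4\cdot 6^{j-1}$ further nodes suffice. In a reader, we concatenate the decompositions of the copies, add the source and the sink of each copy to all of its bags, and cover each connecting arc by one more bag. This needs at most $3\cdot 6^{j-1}+2$ further nodes. In total, no bag is larger than
\[6^j+2+\max(4\cdot 6^{j-1},\,3\cdot 6^{j-1}+2)\leq 3\cdot 6^j.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:yes}
If the instance has a solution, then $\con(H(c))\leq 1$ for every~$c$.
\end{lemma}
\begin{proof}
We use downward induction on $|c|$. For $|c|=r$ there are no lock arcs, so let $|c|<r$. Fix a solution~$y$ and an embedding of each $x^i$ into~$y$. To \emph{advance} a clock means to execute its next two paths, which opens one batch and then closes the previous one.

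We first execute the prologue and the path $f_1f_2\cdots$. Then we go through the letters of~$y$. For a letter~$\sigma$, we take the readers whose embedding uses this occurrence of~$\sigma$ and do the following.
\begin{enumerate}
\item These readers execute their next $(\sigma,1)$-test, one reader after the other.
\item The clock of~$\sigma$ advances.
\item These readers execute their next $(\sigma,0)$-test, one reader after the other.
\item The clock of~$\sigma$ advances again.
\end{enumerate}
Every copy in a test is executed without interruption, by a schedule of congestion at most~$1$. After the last letter of~$y$, all clocks and readers are complete. We end with the path $g_1g_2\cdots$ and the epilogue.

At any time, at most two consecutive batches of each letter contain open arcs, and all of these arcs have different colors. Moreover, at most one copy is in progress. In Step~1 it uses colors from $L(c\,(\sigma,1))$, while the only batch of~$\sigma$ with open arcs has an even index. In Step~3 it uses colors from $L(c\,(\sigma,0))$, while this index is odd. Batches of other letters do not use these colors. Hence the congestion is at most~$1$.
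\end{proof}

\begin{lemma}\label{lem:no}
If the instance has no solution, then in every schedule of $H(c)$ there is a time at which at least $r-|c|$ lock arcs of one color from $L(c)$ are open.
\end{lemma}
\begin{proof}
Again we use downward induction, and the case $|c|=r$ is trivial. Let $|c|<r$ and fix a schedule of $H(c)$. For $j\in[2m_\sigma]$, the $j$-th \emph{tick} of~$\sigma$ is the execution of the last node of $A_{\sigma,j}$.

\begin{claim*}
If a node of a reader is executed after exactly~$j$ ticks of~$\sigma$, then all arcs of the batch $(\sigma,j)$ are open at that time.
\end{claim*}
\begin{claimproof}
The tails lie on $A_{\sigma,j}$. This path ends with the $j$-th tick if $j\geq 1$, and it belongs to the prologue if $j=0$. The heads lie on $R_{\sigma,j}$. This path comes after the next tick if $j<2m_\sigma$, and it belongs to the epilogue otherwise. Every reader is executed after the prologue and before the epilogue.
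\end{claimproof}

There are $N-1$ ticks in total, and the~$N$ copies in a test are executed in disjoint time intervals. So in each test we can choose a \emph{quiet} copy, during whose interval no tick occurs. We say that a $(\sigma,i)$-test \emph{fails} if the number of ticks of~$\sigma$ before its quiet copy is congruent to~$i$ modulo~$2$.

Suppose that some $(\sigma,i)$-test fails. By induction, there is a node of its quiet copy at whose execution $r-|c|-1$ lock arcs of the copy are open and have the same color from $L(c\,(\sigma,i))$. By the claim, a batch contributes one more open arc of this color, and we are done.

Suppose that no test fails. Let~$y$ be the word that lists the letters of the odd-numbered ticks in their order in the schedule. It has exactly $m_\sigma$ occurrences of each letter~$\sigma$. Consider a letter~$\sigma$ of some $x^i$ and the two tests for it in the reader of $x^i$. The number of ticks of~$\sigma$ is even at the quiet copy of the first test and odd at the quiet copy of the second. Hence an odd-numbered tick of~$\sigma$ lies between the two. The tests for successive letters of $x^i$ are executed one after the other, so $x^i$ is a subsequence of~$y$. Thus~$y$ is a solution, a contradiction.
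\end{proof}

Applying Lemmas~\ref{lem:size}, \ref{lem:yes} and~\ref{lem:no} to the empty word~$c$ and using Lemma~\ref{lem:super}, we obtain:
\Sched*

\section{Twin-width of graphs of bounded path-width}\label{sec:tww}
Throughout this section, $H$ is a lock digraph with color set $[K]$, given with a path decomposition whose bags have size at most~$s$. We number the control arcs of~$H$ by $K+1,\dots,K+M$.

\subsection{Stretching the control arcs}
A schedule of congestion~$1$ may have many open control arcs at once. To keep them apart, we give each node a position on a line and let each control arc make a detour to a position of its own.

\begin{lemma}\label{lem:stretch}
In polynomial time we can compute a subdivision~$\Gamma$ of~$H$ and a map $\pos\colon V(\Gamma)\to[K+M]$ with the following properties.
\begin{enumerate}
\item\label{it:sub} Every control arc is subdivided at least once, and no lock arc is subdivided.
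\item\label{it:pos} The positions of adjacent nodes differ by at most~$1$. Both ends of a lock arc of color~$c$ have position~$c$.
\item\label{it:width} The digraph~$\Gamma$ has a strong path decomposition of width at most $6s+2$, which is computed along with~$\Gamma$.
\item\label{it:active} If $\con(H)\leq 1$, then~$\Gamma$ has a schedule in which, at any time, all but at most three active nodes have pairwise distinct positions.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{column} is either the pair of ends of a lock arc or a single node of~$H$ that lies on no lock arc. Each control arc joins two distinct columns, and each column meets at most six control arcs. Replacing nodes by their columns turns the given decomposition into a path decomposition of the graph in which all lock arcs are contrac. We number the columns in the order of their first bags. If a control arc joins columns~$i$ and~$j$ with $i\leq h<j$, then column~$i$ lies in the first bag of column~$h$. For each~$h$ there are therefore at most $6s$ such arcs.

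Let $\Lambda=2(K+M)$. We put column~$i$ into bag number $i\Lambda$ of the strong path decomposition. A control arc between columns~$i$ and~$j$ is replaced by a directed path with one inner node in each bag strictly between $i\Lambda$ and $j\Lambda$. This gives Properties~\ref{it:sub} and~\ref{it:width}.

The ends of a lock arc receive its color as their position, and all other nodes of~$H$ receive position~$1$. Consider the control arc with number $e>K$. Its path has length at least~$\Lambda$. Along this path we let the positions rise in unit steps to~$e$, stay there, and then fall in unit steps to the position of the head. This gives Property~\ref{it:pos}. The first node of the path with position~$e$ is an inner node, which we call the \emph{peak} of the arc.

For Property~\ref{it:active}, take a schedule of~$H$ of congestion at most~$1$ and replace each node~$v$ by the following \emph{round}. For each control arc entering~$v$, execute the inner nodes after its peak. Then execute~$v$. Finally, for each control arc leaving~$v$, execute the inner nodes up to and including its peak.

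Between two rounds, the active nodes are the tails of the open lock arcs of~$H$ and the peaks of its open control arcs. These have pairwise distinct positions. Now consider a time during the round of~$v$ and the nodes that are active at this time but were not active at the start of the round. Before~$v$ is executed, there is at most one of them on each control arc entering~$v$. Afterwards, they are among~$v$ and one node on each control arc leaving~$v$. In both cases there are at most three.
\end{proof}

\subsection{The graph of a lock digraph}
Let $t\geq 3$. Fix a partition of $\{0,1\}^t$ into sets $Q_1,\dots,Q_t$, each of size at least $\lfloor 2^t/t\rfloor\geq 2$. The graph $G=G(H,t)$ has the following vertices.
\begin{itemize}
\item For each node~$v$ of~$\Gamma$ there is a \emph{piece} $C_v=\{v\}\times\{0,1\}^t$. The sets $C_v^h=\{v\}\times Q_h$ with $h\in[t]$ are its \emph{groups}.
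\item For each color $c\in[K]$ there are vertices $x_{c,1},\dots,x_{c,t}$. We denote the set of these $tK$ vertices by~$X$.
\end{itemize}
For all $a\in\{0,1\}^t$ and $h\in[t]$ with $a_h=1$, it has the following edges.
\begin{itemize}
\item For each arc $uv$ of~$\Gamma$, the vertex $(v,a)$ is adjacent to all vertices of the group $C_u^h$.
\item For each lock arc $uv$ of color~$c$, the vertex $(u,a)$ is adjacent to $x_{c,h}$.
\end{itemize}
There are no other edges. So for an arc $uv$, the vertices in a group of $C_u$ have the same neighbors in $C_v$. In contrast, any two vertices of $C_v$ are distinguished by a whole group of $C_u$.

\subsection{From schedules to contraction sequences}
We follow the scheme of~\cite{HR}. Each piece is contracted while respecting the pieces that come later, and its remains are merged with those of earlier pieces as soon as they are no longer needed.

\begin{lemma}\label{lem:complete}
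If $\con(H)\leq 1$, then $\tww(G)\leq 8t+2$.
\end{lemma}
\begin{proof}
Take the schedule of~$\Gamma$ from Property~\ref{it:active} of Lemma~\ref{lem:stretch}. At each of its times we maintain the partition of $V(G)$ with the following parts.
\begin{itemize}
\item The vertices of~$X$ and the vertices in pieces of unexecuted nodes are singletons.
\item Each group of an active node is a part.
\item For each position, the pieces of all finished nodes with this position together form one part, the \emph{bin} of the position, provided that there are such nodes.
\end{itemize}
When a node~$v$ is executed, we restore this invariant in two stages. In the first stage we contract the groups of $C_v$, each by adding one vertex at a time to a growing part. In the second stage we consider the nodes that have just become finished and merge their groups, one at a time, into the respective bins.

\begin{claim*}
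During both stages, no singleton part outside~$X$ has a red neighbor.
\end{claim*}
\begin{claimproof}
Let $\{(u,a)\}$ be such a part. Then either~$u$ comes after~$v$ in the schedule, or $u=v$ and we are in the first stage. The neighbors of $(u,a)$ lie in~$X$ and in the pieces of out-neighbors and in-neighbors of~$u$. The set~$X$ consists of singletons. So do the pieces of the out-neighbors, because these nodes come after~$v$. No group of an in-neighbor $u'$ has been merged into a bin yet. Hence every part that meets $C_{u'}$ lies inside a group of $C_{u'}$, and $(u,a)$ is complete or anticomplete to this group.
\end{claimproof}

Call a part \emph{large} if it is not a singleton. Every large part consists of vertices from pieces of one position, which we regard as the position of the part. A large part that is not a bin lies in the piece of~$v$ or of a node that was active just before~$v$ was executed, and each such piece contains at most~$t$ large parts. By the choice of the schedule, any three consecutive positions carry at most $3+3+1=7$ of these nodes. Together with the bins, they carry at most $7t+3$ large parts.

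By the claim and Property~\ref{it:pos}, a red neighbor of a large part with position~$i$ is another large part with position $i-1$, $i$ or $i+1$, or one of $x_{i,1},\dots,x_{i,t}$. There are at most $(7t+2)+t$ of these. The red neighbors of a vertex $x_{c,h}$ are large parts with position~$c$, so there are at most $7t+3$ of them.

When all nodes are executed, only the bins and the vertices of~$X$ remain. We give $x_{c,h}$ the position~$c$. Each position then has at most $t+1$ parts, and edges only join equal or consecutive positions. We merge the parts of each position into one, which keeps the red degree below $3(t+1)$. Finally, we merge the resulting parts in the order of their positions, with red degree at most~$2$.
\end{proof}

\subsection{From contraction sequences to schedules}

\begin{lemma}\label{lem:sound}
If $\tww(G)\leq\lfloor 2^t/t\rfloor-2$, then $\con(H)<2^t$.
\end{lemma}
\begin{proof}
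Set $D=\lfloor 2^t/t\rfloor-2$, and let $\PP_1,\dots,\PP_n$ be a contraction sequence of~$G$ of width at most~$D$. Let $S_i$ be the set of nodes~$v$ of~$\Gamma$ such that two vertices of $C_v$ share a part of $\PP_i$. Then
\[\emptyset=S_1\subseteq S_2\subseteq\dots\subseteq S_n=V(\Gamma).\]

\begin{claim*}
If $uv$ is an arc of~$\Gamma$ and $v\in S_i$, then $u\in S_i$.
\end{claim*}
\begin{claimproof}
Let $(v,a)$ and $(v,a')$ be distinct vertices in one part of $\PP_i$, and choose~$h$ with $a_h\neq a'_h$. Every vertex of $C_u^h$ distinguishes them. This group has at least $D+2$ vertices, and by Observation~\ref{obs} they lie in at most $D+1$ parts. So two of them share a part.
\end{claimproof}

By the claim, $\Gamma$ has a schedule in which every $S_i$ is an initial segment. Its restriction to $V(H)$ is a schedule of~$H$, and we bound the congestion of this schedule.

Fix a time and a color~$c$. For some $i\geq 2$, the set of executed nodes of~$H$ contains $S_{i-1}\cap V(H)$ and is contained in $S_i$. So every open lock arc $uv$ of color~$c$ satisfies $u\in S_i$ and $v\notin S_{i-1}$. For each such arc, choose a part $Y_u$ of $\PP_i$ that contains two vertices of $C_u$. These two vertices are distinguished by one of $x_{c,1},\dots,x_{c,t}$. By Observation~\ref{obs}, there are at most $t(D+1)$ different parts $Y_u$.

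It remains to show that distinct open lock arcs $uv$ and $u'v'$ of color~$c$ have $Y_u\neq Y_{u'}$. Suppose otherwise. Then some $b\in C_u$ and some $b'\in C_{u'}$ share a part of $\PP_i$. Let $C_u^h$ be the group of~$b$, and let
\[W=\{(v,a)\colon a\in\{0,1\}^t,\ a_h=1\}.\]
All vertices of~$W$ are adjacent to~$b$. The lock arcs form a matching and all control arcs are subdivided, so $u'$ is neither equal nor adjacent to~$v$ in~$\Gamma$. Hence no vertex of~$W$ is adjacent to~$b'$. By Observation~\ref{obs}, the set~$W$ meets at most $D+1$ parts of $\PP_i$. On the other hand, $v\notin S_{i-1}$ means that the $2^{t-1}$ vertices of~$W$ lie in distinct parts of $\PP_{i-1}$. Thus~$W$ meets at least $2^{t-1}-1$ parts of $\PP_i$. For $t\geq 3$ we have $2^{t-1}-1\geq\lfloor 2^t/t\rfloor=D+2$, a contradiction.

Consequently, at most $t(D+1)<2^t$ lock arcs of color~$c$ are open.
\end{proof}

\subsection{The gap}

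\Main*
\begin{proof}
We reduce from the problem in Theorem~\ref{thm:sched} with $r=2^t$, so $K=6^r$ and $s=3\cdot 6^r$. Since~$t$ is fixed, the graph $G=G(H,t)$ can be computed in polynomial time. If $\con(H)\leq 1$, then $\tww(G)\leq 8t+2$ by Lemma~\ref{lem:complete}. If $\con(H)\geq 2^t$, then $\tww(G)\geq\lfloor 2^t/t\rfloor-1$ by Lemma~\ref{lem:sound}. For $t\geq 10$ these two cases exclude each other.

The set~$X$ has $t\cdot 6^r\leq w$ vertices. Replacing each node in the strong path decomposition of~$\Gamma$ by its piece gives a strong path decomposition of $G-X$ of width at most
\[2^t(6s+2)\leq 20\cdot 2^t\cdot 6^r\leq 6^{t+r}=w.\qedhere\]
\end{proof}

\Approx*
\begin{proof}
Choose~$\gamma$ with $g(d)\leq\gamma\, 2^{d/9}$ for all $d\geq 0$, and then $t\geq 10$ with $\gamma\, 2^{(8t+2)/9}<\lfloor 2^t/t\rfloor-1$. Let $k=3\cdot 6^{t+2^t}$. The graphs in Theorem~\ref{thm:main} have path-width less than~$k$. On these graphs, the algorithm would return a sequence of width less than $\lfloor 2^t/t\rfloor-1$ in the first case of the theorem, and it cannot do so in the second.
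\end{proof}

\section{Strong tree decompositions of bounded degree}\label{sec:positive}
The vertices of~$X$ let distant pieces of~$G$ compete with each other. Without such vertices, and at the price of a constant factor, it is enough to coordinate neighboring bags.

\Positive*
\begin{proof}
Let~$T$ be the tree and $B_i$, $i\in V(T)$, the bags, and let $d=\tww(G)$. We write $N[i]$ for the closed neighborhood of~$i$ in~$T$. A partial contraction sequence is \emph{internal} if it ends with the partition into the non-empty bags.

\begin{claim*}
There is an internal sequence of width at most $(\delta+1)(d+2)$.
\end{claim*}
\begin{claimproof}
We follow an optimal contraction sequence. When it merges~$Y$ and~$Y'$ to form a partition~$\PP$, we merge $Y\cap B$ and $Y'\cap B$ for each bag~$B$ that meets both, one bag at a time. A part~$Z$ occurring in this step lies in a bag $B_i$ and in a part $Z^*$ of~$\PP$. Each red neighbor of~$Z$ lies in a bag indexed by $N[i]$, and in $Z^*$ or one of the at most~$d$ red neighbors of $Z^*$. Within one bag, these at most $d+1$ sets are divided into at most $d+2$ parts, because only $Y\cup Y'$ can still be split.
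\end{claimproof}

Next, we compute an internal sequence of minimum width. A \emph{plan} for a node~$i$ is an internal sequence for the subgraph induced by the bags indexed by $N[i]$. Its \emph{cost} is the largest red degree that a part inside $B_i$ reaches. The number of plans for~$i$ is bounded by a computable function of~$k$ and~$\delta$. Plans for adjacent nodes~$i$ and~$j$ are \emph{compatible} if they perform the same merges in the same order within $B_i\cup B_j$.

An internal sequence for~$G$ induces a plan for every node. The plans of adjacent nodes are compatible, and their maximum cost is the width of the sequence. Conversely, every such family of plans is induced by an internal sequence. To see this, root~$T$ and add the plans in breadth-first order. When a node~$j$ with parent~$i$ is added, the only bags of its plan that occurred before are $B_i$ and $B_j$. On these bags the plan agrees with the sequence built so far, so its remaining merges can be inserted. Hence dynamic programming over~$T$, with the plans as states, finds an internal sequence of minimum width within the stated time.

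After this sequence, the parts are the bags. We repeatedly merge the bag of a leaf into the bag of its neighbor and delete the leaf. The parts remain the bags of a strong tree decomposition whose tree has maximum degree at most~$\delta$, so the red degree is at most~$\delta$.
\end{proof}

\section{Conclusion and further research}
We showed that, unless $\mathrm{P}=\mathrm{NP}$, twin-width has no polynomial-time approximation within a subexponential function of the optimum on classes of bounded path-width (Theorem~\ref{thm:main} and Corollary~\ref{cor:approx}). Thus the exact algorithm for tree-depth~\cite{DGGGW} has no counterpart for path-width, tree-width or clique-width, not even an approximate one with a polynomial guarantee. The hardness arises when a constant number of vertices is added to a graph of bounded bandwidth. Without these vertices, a given layout suffices for a constant factor (Theorem~\ref{thm:positive}).

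Two parameters are not reached by our reduction. Is there a constant-factor approximation for graphs of bounded feedback vertex number? Is there one for graphs with a strong tree decomposition of bounded width when the degree of the tree is unrestricted? It would also be interesting to know how small the path-width in Theorem~\ref{thm:main} can be. Since twin-width is at most linear in path-width, it must be at least of order $2^t/t$, whereas our bound is doubly exponential in~$t$.

\end{document}
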